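\documentclass{amsart}
\usepackage{amssymb,enumerate}
\usepackage{geometry}
\newcommand{\PP}{\mathbb{P}}
\newcommand{\KK}{\mathbb{K}}
\newcommand{\OO}{\mathcal{O}}
\newcommand{\cM}{\mathcal{M}}
\newcommand{\cE}{\mathcal{E}}
\newcommand{\cV}{\mathcal{V}}
\newcommand{\cR}{\mathcal{R}}
\newcommand{\cL}{\mathcal{L}}
\newcommand{\Mt}{\mathcal{M}^{\mathrm{tor}}}
\newcommand{\Mf}{\mathcal{M}^{\mathrm{fin}}}
\newcommand{\hvol}{\widehat{\operatorname{vol}}}
\DeclareMathOperator{\mob}{mob}
\DeclareMathOperator{\mc}{mc}
\DeclareMathOperator{\Tr}{Tr}
\DeclareMathOperator{\Der}{Der}
\DeclareMathOperator{\Rel}{Rel}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\theoremstyle{remark}
\newtheorem{remark}{Remark}[section]
\newtheorem{conjecture}{Conjecture}[section]
\numberwithin{equation}{section}

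\begin{document}

\title{On the mobility of cycles of codimension two}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
This paper has two main results. First, we show that the largest number of general points of $\PP^n$ lying on an effective cycle of codimension two and degree $d$ is $d^{n/2}/n!+O(d^{(n-1)/2})$. For $n=3$ this proves a conjecture of D.~Perrin on space curves. Second, we show that the mobility of $H^2$ equals $H^n$ for every ample divisor $H$ on a projective $n$-fold, which answers a question of B.~Lehmann in codimension two. As an application, the mobility of a curve class on a threefold equals its volume, as conjectured by Lehmann and Xiao. The proofs combine an Okounkov-type valuation on the space of infinitesimal deformations with isoperimetric inequalities on the generic plane section.
\end{abstract}

\maketitle

\section{Introduction and main results}

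\subsection{Introduction and background}

We work over $\mathbb{C}$. The hypersurfaces of degree $s$ in $\PP^n$ form a linear system, so one of them passes through $\binom{s+n}{n}-1$ general points, and none passes through more. In higher codimension there is no linear system to count with, and even the leading term of the corresponding number has been unknown.

For $n\geq3$, let $N_n(d)$ be the largest integer $N$ such that $N$ general points of $\PP^n$ lie on an effective cycle of codimension two and degree $d$. A complete intersection of two hypersurfaces of degree $s$ has degree $s^2$ and can be made to pass through about $s^n/n!$ general points. In his study of curves through general points, D.~Perrin \cite{Pe} conjectured that in $\PP^3$ one cannot do asymptotically better. We state this in the form discussed in \cite{Le}, where singular and reducible curves are allowed.

\begin{conjecture}[Perrin]\label{c:perrin}
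$N_3(d)\sim\frac16 d^{3/2}$ as $d\to\infty$.
\end{conjecture}

B.~Lehmann \cite{Le} placed this problem in a general theory. Let $X$ be a projective manifold of dimension $n$, and let $\alpha$ be an integral numerical class of cycles of codimension $c$, where $0<c<n$. The \textbf{mobility count} $\mc(\alpha)$ is the largest $N$ such that $N$ general points of $X$ lie on an effective cycle of class $\alpha$. The \textbf{mobility} of $\alpha$ is
\[
\mob(\alpha):=\limsup_{l\to\infty}\frac{\mc(l\alpha)}{l^{n/c}/n!}.
\]
It extends to a continuous function on real classes, homogeneous of degree $n/c$ (cf. \cite{Le}). For $c=1$ it is the usual volume of a divisor. The first thing to ask of a volume for cycles is its value on complete intersections, and Lehmann asked whether the following holds.

\begin{conjecture}[Lehmann's question]\label{c:lehmann}
If $H$ is an ample divisor on $X$, then $\mob(H^c)=H^n$.
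\end{conjecture}

Conjecture \ref{c:perrin} is the case $X=\PP^3$, $c=2$. For a pseudoeffective curve class $\alpha$ there is a second volume, introduced by J.~Xiao \cite{Xi} and defined by intersection numbers:
\[
\hvol(\alpha):=\inf_{A\ \text{nef and big}}\Big(\frac{A\cdot\alpha}{(A^n)^{1/n}}\Big)^{n/(n-1)}.
\]

\begin{conjecture}[Lehmann--Xiao \cite{LX}]\label{c:lx}
$\mob(\alpha)=\hvol(\alpha)$ for every pseudoeffective curve class $\alpha$.
\end{conjecture}

Perrin's upper bound for smooth space curves has the right order $d^{3/2}$ but a larger constant. The best general estimates that we know of are the following.

\begin{theorem}[\cite{Le}, \cite{LX}]\label{t:known}
The class $\ell$ of a line in $\PP^3$ satisfies $1\leq\mob(\ell)<3.54$. Every pseudoeffective curve class $\alpha$ on a projective manifold of dimension $n$ satisfies
\begin{equation}\label{e:lx}
\hvol(\alpha)\leq\mob(\alpha)\leq n!\,\hvol(\alpha).
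\end{equation}
\end{theorem}

Lehmann and Xiao also showed that Conjecture \ref{c:lx} follows from the case $c=n-1$ of Conjecture \ref{c:lehmann}.

\subsection{Cycles of codimension two in projective space}

Our first result proves Conjecture \ref{c:perrin}, together with its analogue in every dimension.

\begin{theorem}[\textbf{Main Theorem 1}]\label{t:main1}
For every $n\geq3$,
\[
N_n(d)=\frac{d^{n/2}}{n!}+O\big(d^{(n-1)/2}\big),
\]
where the implied constant depends only on $n$.
\end{theorem}

An explicit bound for irreducible subvarieties is given in Proposition \ref{p:explicit}.

Our argument resembles the way He and Zhou \cite[Sections 4 and 5]{HZ} treat generalized Kodaira dimensions. They measure an incomplete system of sections by means of a valuation, in the manner of Okounkov (cf. \cite{KK}, \cite{LM}), and they bound it by the contributions of a general fiber and of the base. We use a valuation on the space $T$ of infinitesimal deformations of a subvariety $Y$ of codimension two, fibered over $\PP^{n-2}$ by a generic projection.

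If $Y$ contains $N$ general points, then $\dim T\geq2N$; the use of normal fields for this problem goes back to \cite{Pe}. The valuation cuts $T$ into spaces $W_0\supset W_1\supset\cdots$ of normal vectors along the generic plane section of $Y$. We prove three facts about them.
\begin{enumerate}[1.]
\item Multiplication by linear polynomials maps $W_{l+1}$ into $W_l$. This comes from differentiating with respect to the plane, as in \cite{EKL} and in the theory of generic initial ideals.
\item $W_2$ is isotropic for a symplectic form, so $\dim W_2\leq d$. This comes from the trace of a $2$-form, as in \cite{Mu} and \cite{Gr}.
\item In the main case, $\sqrt{\dim W_l}$ has to decrease at essentially unit speed, as it does for a complete intersection.
\end{enumerate}
The third fact is the heart of the paper. It is an isoperimetric inequality for subspaces of a finite field extension. Inequalities of this general kind appear in \cite{BSZ}, and the rank one case is close to the connectedness theorem of Gruson and Peskine \cite{GP}. What gives the constant $1/n!$ is a sharp inequality in rank two (Proposition \ref{p:ranktwo}).

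\subsection{Mobility on projective manifolds}

A degeneration to a union of linear spaces transfers Theorem \ref{t:main1} to every projective manifold.

\begin{theorem}[\textbf{Main Theorem 2}]\label{t:main2}
Let $X$ be a projective manifold of dimension $n\geq3$. For every pseudoeffective class $\alpha$ of codimension two and every ample divisor $A$,
\begin{equation}\label{e:main2}
\mob(\alpha)\leq\frac{(A^{n-2}\cdot\alpha)^{n/2}}{(A^n)^{(n-2)/2}}.
\end{equation}
Moreover, $\mob(H^2)=H^n$ for every ample divisor $H$.
\end{theorem}

\begin{corollary}\label{c:three}
On a projective manifold of dimension three, $\mob(\alpha)=\hvol(\alpha)$ for every pseudoeffective curve class $\alpha$.
\end{corollary}

\begin{remark}
Thus Conjecture \ref{c:lehmann} holds for $c=2$ in all dimensions, and all three conjectures hold for threefolds. We do not settle the case $c\geq3$. The symplectic form above exists only when the normal bundle has rank two.
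\end{remark}

The paper is organized as follows. Section \ref{s:prelim} introduces the generic plane section, the valuation and the deformation space. Section \ref{s:iso} proves the isoperimetric inequalities. Theorem \ref{t:main1} is proved in Section \ref{s:main1}, and Theorem \ref{t:main2} and Corollary \ref{c:three} in Section \ref{s:main2}. Throughout, we put $\binom b2=0$ for all integers $b<2$.

\section{Preliminaries}\label{s:prelim}

\subsection{The generic plane section}

Put $m=n-2$, and let $t=(t_1,\dots,t_m)$, $y=(y_1,y_2)$ be coordinates on $\mathbb{A}^n\subset\PP^n$. Let $Y\subset\PP^n$ be an integral subvariety of dimension $m$ and degree $d$. We assume that $Y$ meets $\mathbb{A}^n$ and that $t_1,\dots,t_m$ are algebraically independent on $Y$. Fix an algebraically closed field $k\subset\mathbb{C}$, of finite transcendence degree over $\mathbb{Q}$, over which $Y$ is defined.

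The generic plane has equations
\begin{equation}\label{e:plane}
t_j=c_{j0}+c_{j1}y_1+c_{j2}y_2,\qquad 1\leq j\leq m.
\end{equation}
More precisely, take indeterminates $c_{j1},c_{j2}$, put
\[
k':=k(c_{j1},c_{j2})_{j},\qquad F:=k(Y)(c_{j1},c_{j2})_{j},
\]
and define $c_{j0}\in F$ by \eqref{e:plane}. Then $(c_{10},\dots,c_{m0})$ is the projection of $Y_{k'}$ to $\PP^m$ from the generic line in the hyperplane at infinity. This projection is finite of degree $d$. Hence
\[
\KK:=k'(c_{10},\dots,c_{m0})\quad\text{satisfies}\quad F=\KK[y_1,y_2],\quad [F:\KK]=d.
\]
So the generic plane section of $Y$ is a closed point $z\in\mathbb{A}^2_\KK\subset\PP^2_\KK$ with residue field $F$.

Let $R_j$ be the space of polynomials in $y$ over $\KK$ of degree at most $j$. Let $\iota(j)$ be the dimension of the subspace of those vanishing at $z$, and let $\sigma$ be the least $j$ with $\iota(j)>0$. For a $\KK$-subspace $U$ of an $F$-vector space, we write
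\[
U^+:=R_1U=U+y_1U+y_2U.
\]
Dimensions of such subspaces are always taken over $\KK$.

The derivations $\partial_{ji}=\partial/\partial c_{ji}$ $(i=0,1,2)$ of $\KK$ over $k$ extend uniquely to commuting derivations of $F$. Put
\[
D_j:=\partial_{j0},\qquad \nabla_{ji}:=\partial_{ji}-y_iD_j\quad(i=1,2).
\]
Comparing values on $\KK$, we see that $\nabla_{ji}$ is the partial derivative with respect to $c_{ji}$ of the purely transcendental extension $F/k(Y)$. Thus the common kernel of the $\nabla_{ji}$ is $k(Y)$. With the convention $y_0=1$ we get
\begin{equation}\label{e:move}
\partial_{ji}f=y_iD_jf\qquad(f\in k(Y),\ i=0,1,2).
\end{equation}

For space curves, the next lemma is Laudal's generalized trisecant lemma \cite{La}. We include a proof for all $n$.

\begin{lemma}\label{l:laudal}
If $d>\sigma(\sigma+1)$, then $Y$ lies on a hypersurface of degree $\sigma$.
\end{lemma}

\begin{proof}
Let $G\in R_\sigma$ be a nonzero polynomial vanishing at $z$. It is irreducible, since $\sigma$ is minimal. Clearing denominators, we take $G$ to be irreducible in the polynomial ring $k[c,y]$. The polynomial $\nabla_{ji}G=\partial_{ji}G-y_i\partial_{j0}G$ has degree at most $\sigma+1$ in $y$, and it vanishes at $z$. By B\'ezout's theorem and Gauss's lemma, $G$ divides $\nabla_{ji}G$.

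Use \eqref{e:plane} to write $k[c,y]=k[t,y,c_{j1},c_{j2}]$. In these variables $\nabla_{ji}=\partial/\partial c_{ji}$, so $\nabla_{ji}G=0$ for all $j,i$. Hence $G\in k[t,y]$. It vanishes on $Y$, and its degree equals the degree $\sigma$ of its restriction to the generic plane.
\end{proof}

\subsection{A valuation and its leading coefficients}

Order $\mathbb{N}^m$ first by total degree and then lexicographically, and denote this order by $\prec$. Let $\epsilon_1,\dots,\epsilon_m$ be the unit vectors.

Let $T\subset k(Y)^r$ be a finite-dimensional $k$-subspace with basis $(v_\nu)$. For $s=\sum\kappa_\nu\otimes v_\nu\in\KK\otimes_kT$ and $\alpha\in\mathbb{N}^m$, put
\[
s_\alpha:=\sum\kappa_\nu D^\alpha v_\nu\in F^r.
\]
Up to factorials, these are the Taylor coefficients of $s$ along the plane section. The $v_\nu$ are linearly independent over $k'$, which is the field of constants of $D_1,\dots,D_m$. By the Wronskian criterion, every $s\neq0$ has some $s_\alpha\neq0$. The least such $\alpha$ is the valuation of $s$. Define the spaces of leading coefficients
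\[
U_\alpha:=\{s_\alpha:\ s\in\KK\otimes_kT,\ s_\beta=0\text{ for all }\beta\prec\alpha\},\qquad W_l(T):=\sum_{|\alpha|=l}U_\alpha.
\]
In particular, $W_0(T)$ is the $\KK$-span of $T$ in $F^r$.

\begin{lemma}\label{l:val}
We have $W_{l+1}(T)^+\subset W_l(T)$ for all $l\geq0$, and
\begin{equation}\label{e:count}
\dim_kT\leq\sum_{l\geq0}\binom{l+m-1}{m-1}\dim W_l(T).
\end{equation}
\end{lemma}

\begin{proof}
The $U_\alpha$ are the graded pieces of a filtration of $\KK\otimes_kT$. So $\dim_kT=\sum\dim U_\alpha$, which gives \eqref{e:count}.

Let $\partial_{ji}$ act on $\KK\otimes_kT$ through the first factor. By \eqref{e:move} and the Leibniz rule,
\begin{equation}\label{e:leibniz}
\partial_{ji}(s_\beta)=(\partial_{ji}s)_\beta+\sum_{\gamma\leq\beta}\binom\beta\gamma D^\gamma(y_i)\,s_{\beta-\gamma+\epsilon_j}.
\end{equation}
Suppose that $s$ has valuation $\alpha\neq0$, and choose $j$ with $\alpha_j>0$. For $\beta\preceq\alpha-\epsilon_j$ the left side of \eqref{e:leibniz} is zero. So is each term of the sum, except the term with $\beta=\alpha-\epsilon_j$ and $\gamma=0$. Hence $(\partial_{ji}s)_\beta=0$ for $\beta\prec\alpha-\epsilon_j$, and $(\partial_{ji}s)_{\alpha-\epsilon_j}=-y_is_\alpha$. Letting $i=0,1,2$, we obtain $U_\alpha^+\subset U_{\alpha-\epsilon_j}$.
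\end{proof}

\subsection{Infinitesimal deformations}\label{ss:def}

We deform $Y$ by differentiating the coefficients of its equations. A derivation $\delta\in\Der(k)$ has a unique extension $\delta^0$ to $k(Y)$ that kills $t_1,\dots,t_m$. Put $v_\delta:=(\delta^0y_1,\delta^0y_2)$. From now on
\[
T:=\{v_\delta:\delta\in\Der(k)\}\subset k(Y)^2,\qquad W_l:=W_l(T)\subset F^2.
\]
The space $T$ is finite-dimensional over $k$. We call $N$ points of $\mathbb{A}^n(\mathbb{C})$ \emph{independent} if their $nN$ coordinates are algebraically independent over $\mathbb{Q}$.

\begin{lemma}\label{l:points}
Suppose that $Y$ contains $N$ independent points. For every surjective $k(Y)$-linear map $\rho:k(Y)^2\to k(Y)^r$ we have $\dim_k\rho(T)\geq rN$.
\end{lemma}

\begin{proof}
Let $E=k(Y^N)$. The $nN$ coordinate functions in $E$ are algebraically independent over $\mathbb{Q}$, because any relation among them would hold at the given points. So there are derivations of $E$ that kill all the $t$-coordinates and take arbitrary values on the $2N$ $y$-coordinates.

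A derivation of $E$ killing the $t$-coordinates is determined by its restriction to $k$, which lies in $E\otimes_k\Der(k)$. Therefore the map $E\otimes_kT\to(E^2)^N$, given by pulling back from the $N$ factors, is surjective. Applying $\rho$ on each factor, we get a surjection $E\otimes_k\rho(T)\to(E^r)^N$.
\end{proof}

Let $\tilde\delta$ be the extension of $\delta$ to $F$ that kills all $c_{ji}$, $i=0,1,2$. It preserves $\KK$. The vector $u_\delta:=(\tilde\delta y_1,\tilde\delta y_2)$ is the velocity of $z$ inside the fixed generic plane.

To compare $u_\delta$ with $v_\delta$, extend $\delta^0$ to $F$ by killing all $c_{j1},c_{j2}$. Let $C$ be the $m\times2$ matrix $(c_{j1},c_{j2})_j$, and let $Dy$ be the $2\times m$ matrix $(D_jy_i)$. Comparing values on $\KK$ gives $\tilde\delta=\delta^0+\sum_j(Cv_\delta)_jD_j$. Thus
\begin{equation}\label{e:g}
u_\delta=gv_\delta,\qquad g:=1+(Dy)C.
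\end{equation}
By \eqref{e:plane}, $\det g=\det(1+C\,Dy)=\det(D_jt_l)$. This is nonzero, since $t$ is a transcendence basis of $F/k'$. We define
\[
\langle w,w'\rangle:=\Tr_{F/\KK}\det(gw,gw'),\qquad w,w'\in F^2.
\]
This is a nondegenerate alternating $\KK$-bilinear form, and $\langle fw,w'\rangle=\langle w,fw'\rangle$ for $f\in F$. By an \emph{$F$-line} we mean a one-dimensional $F$-subspace $\Lambda\subset F^2$. Every $F$-line satisfies $\dim\Lambda=d$ and $\Lambda^\perp=\Lambda$.

\begin{lemma}\label{l:orth}
If $l+l'\geq3$, then $\langle W_l,W_{l'}\rangle=0$. In particular, $\dim W_2\leq d$.
\end{lemma}

\begin{proof}
We first show that $P:=\Tr_{F/\KK}\det(u_\delta,u_{\delta'})$ is a polynomial over $k'$ of degree at most two in $c_{10},\dots,c_{m0}$.

Choose a field of definition $k_1\subset k$ of $Y$ that is finitely generated over $\overline{\mathbb{Q}}$ and over which $k$ is algebraic. By linearity we may assume that $\delta,\delta'\in\Der(k_1)$. Let $B$ be a smooth variety over $\overline{\mathbb{Q}}$ with function field $k_1(c_{j1},c_{j2})_j$. After shrinking $B$, the derivations $\delta,\delta'$ give regular vector fields on $B$, and $Y$ spreads out to a variety $\mathcal{Y}\subset B\times\PP^n$ that is finite over $B\times\PP^m$.

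Recall that the trace of a regular differential form under a proper generically finite surjection of smooth varieties is regular (cf. \cite{Gr}). We apply this on a resolution of $\mathcal{Y}$. The form $dy_1\wedge dy_2$ is regular over $B\times\mathbb{A}^m$, and $P$ is the value of its trace on $(\delta,\delta')$. So $P$ is a polynomial. Over the standard chart of $\PP^m$ on which $1/c_{j0}$ is a coordinate, the functions $y_i/c_{j0}$ are regular. The same argument shows that $P/c_{j0}^2$ is regular there. Hence $\deg P\leq2$.

Now let $s=\sum\kappa_\nu\otimes v_\nu$ and $s'=\sum\kappa'_\mu\otimes v_\mu$ have valuations $\alpha$ and $\beta$, with $|\alpha|+|\beta|\geq3$. Put $P_{\nu\mu}=\langle v_\nu,v_\mu\rangle$. Then $D^{\alpha+\beta}P_{\nu\mu}=0$ by the first part. The element $\sum\kappa_\nu D^\gamma(gv_\nu)$ vanishes for $\gamma\prec\alpha$ and equals $gs_\alpha$ for $\gamma=\alpha$, and similarly for $s'$. Since the trace commutes with the $D_j$, the Leibniz rule gives
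\[
0=\sum_{\nu,\mu}\kappa_\nu\kappa'_\mu D^{\alpha+\beta}P_{\nu\mu}=\binom{\alpha+\beta}{\alpha}\langle s_\alpha,s'_\beta\rangle.\qedhere
\]
\end{proof}

\begin{lemma}\label{l:sing}
If an integral curve of degree $e$ in $\PP^2_\KK$ is singular at $z$, then $\dim W_0\leq\iota(e)$.
\end{lemma}

\begin{proof}
Let $G\in R_e$ be the equation of the curve, and let $\mathfrak{D}$ be the $\KK$-span of the derivations $\tilde\delta$. By \eqref{e:g}, $gW_0$ is the image of the map $\mathfrak{D}\to F^2$, $\theta\mapsto(\theta y_1,\theta y_2)$.

For $\theta\in\mathfrak{D}$, let $G^\theta\in R_e$ be obtained by applying $\theta$ to the coefficients of $G$. Apply $\theta$ to the identity $G(y_1,y_2)=0$ in $F$. Both partial derivatives of $G$ vanish at $z$, so $G^\theta$ vanishes at $z$. Thus the linear map $\theta\mapsto G^\theta$ has rank at most $\iota(e)$.

The curve has only finitely many singular points. So $y_1,y_2\in F$ are algebraic over the field generated by the coefficients of $G$. Therefore $G^\theta=0$ implies $\theta y_1=\theta y_2=0$, and the lemma follows.
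\end{proof}

\section{Isoperimetric inequalities on the generic plane section}\label{s:iso}

In this section we assume that $d\leq\sigma(\sigma+1)$. Let $a$ be the least positive integer with $a(a-1)\geq d$. Then
\begin{equation}\label{e:a}
a^2-3a+3\leq d\leq2\binom a2,\qquad \sigma\geq a-1.
\end{equation}
For a $\KK$-subspace $U$ of a finite-dimensional $F$-vector space $Q$, we define its \textbf{boundary}
\[
\phi(U):=\dim U^+-\dim U.
\]
The model is the space $R_{b-2}$ inside the polynomial ring, which has dimension $\binom b2$ and boundary $b$.

\subsection{The sheaf attached to a subspace}

Regard $Q$ as a skyscraper sheaf at $z$ on $\PP^2=\PP^2_\KK$. Identify $H^0(\OO(j))$ with $R_j$, and trivialize $\OO(j)$ accordingly near $z$. Let $\Rel$ be the kernel of $R_1\otimes U\to U^+$. Define $\cM$, $\cV$ and $\cR$ by the exact sequences
\begin{equation}\label{e:seq}
0\to\cV\to\Rel\otimes\OO(-1)\to\cR\to0,\qquad 0\to\cR\to U\otimes\OO\to\cM\to0,
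\end{equation}
where $\cR$ is the image of the natural map $\Rel\otimes\OO(-1)\to U\otimes\OO$. The sheaf $\cV$ is reflexive, hence locally free.

The inclusion $U\subset Q$ induces a map $\pi:\cM\to Q$. Composing with $\pi$ shows that the images of $U$ in $H^0(\cM)$ and of $R_1\otimes U$ in $H^0(\cM(1))$ are copies of $U$ and $U^+$. The image under $\pi$ of any subsheaf of $\cM$ is an $F$-subspace of $Q$.

Let $\Mf\subset\Mt\subset\cM$ be the largest subsheaf of finite length and the torsion subsheaf, and put $\cE=\cM/\Mt$. Let $\ell$ be a general line. We use the following integers:
\begin{itemize}
\item $\tau$ is the sum of the degrees of the curves in the support of $\Mt$, counted with their multiplicities;
\item $q_1\geq q_2\geq\cdots$ are defined by $\cE|_\ell\cong\bigoplus\OO_\ell(q_i-2)$;
\item $\psi:=h^1(\cV|_\ell(1))$.
\end{itemize}
Since $\cE$ is globally generated, $q_i\geq2$. Since $\cE$ is torsion-free,
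\begin{equation}\label{e:h0}
h^0(\cE)\leq\sum_{j\geq0}h^0(\cE|_\ell(-j))=\sum_i\binom{q_i}2\leq\binom{\sum q_i}{2}.
\end{equation}

\begin{lemma}\label{l:sheaf}
The following statements hold.
\begin{enumerate}[a{\textup{)}}]
\item $\phi(U)=\tau+\sum q_i+\psi$.
\item The image of $\pi(\Mf)$ in $Q/U^+$ has dimension at most $\binom\psi2$.
\item If $Q=F^2$ and $\langle U^+,U\rangle=0$, then $\langle\pi(\Mf),\pi(\Mt)\rangle=0$.
\end{enumerate}
\end{lemma}

\begin{proof}
a) The sequences \eqref{e:seq} remain exact on $\ell$, and $\ell$ does not contain $z$. Denote an equation of $\ell$ by the same letter. The cokernel of $\Rel\to U\otimes H^0(\OO_\ell(1))$ is $U^+/\ell U$, which has dimension $\phi(U)$.

Twist the restricted sequences by $\OO_\ell(1)$. The first one shows that $H^1(\cR|_\ell(1))=0$ and that the cokernel of $\Rel\to H^0(\cR|_\ell(1))$ is $H^1(\cV|_\ell(1))$. The second one then gives
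\[
\phi(U)=\psi+h^0(\cM|_\ell(1))=\psi+\tau+\sum q_i.
\]

b) Consider the composite connecting maps
\[
\Delta_j:H^0(\cM(j))\to H^1(\cR(j))\to H^2(\cV(j)),\qquad j\in\mathbb{Z}.
\]
They commute with multiplication by polynomials. By \eqref{e:seq}, $\Delta_0$ and $\Delta_1$ are surjective, with kernels $U$ and $U^+$. Since $\pi(\Mf)\subset\pi(H^0(\cM(1)))$, it is enough to bound $h^2(\cV(1))$. The numbers $h^1(\cV|_\ell(j))$ decrease strictly with $j$ until they reach zero. Hence
\[
h^2(\cV(1))\leq\sum_{j\geq2}h^1(\cV|_\ell(j))\leq(\psi-1)+(\psi-2)+\dots+1=\binom\psi2.
\]

c) For $v\in U$, the functional $\mu\mapsto\langle\pi\mu,v\rangle$ on $H^0(\cM(1))$ vanishes on $U^+$. So it equals $\lambda(v)\circ\Delta_1$ for a unique element
\[
\lambda(v)\in H^2(\cV(1))^*=H^0(\cV^\vee(-4)).
\]
This defines a map $\lambda:U\otimes\OO\to\cV^\vee(-4)$. For $\xi\in R_j\otimes U$, the section $\lambda(\xi)$ lies in $H^0(\cV^\vee(j-4))=H^2(\cV(1-j))^*$. Since $\langle fw,w'\rangle=\langle w,fw'\rangle$, we have
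\begin{equation}\label{e:dual}
\lambda(\xi)(\Delta_{1-j}\mu)=\langle\pi\mu,\pi\xi\rangle\qquad\text{for all }\mu\in H^0(\cM(1-j)).
\end{equation}

If $\xi\in\Rel$, then $j=1$ and $\pi\xi=0$. As $\Delta_0$ is surjective, $\lambda(\xi)=0$. Thus $\lambda$ factors through $\cM$. It kills $\Mt$, because $\cV^\vee$ is locally free.

For $j\gg0$, every element of $\pi(\Mt)$ has the form $\pi\xi$, where $\xi\in R_j\otimes U$ represents a section of $\Mt(j)$. Every element of $\pi(\Mf)$ has the form $\pi\mu$ with $\mu\in H^0(\cM(1-j))$. Now c) follows from \eqref{e:dual}.
\end{proof}

\subsection{Rank one}

\begin{proposition}\label{p:rankone}
Let $Q$ have dimension one over $F$.
\begin{enumerate}[a{\textup{)}}]
\item If $U\subset Q$ and $\dim U^+\leq d/2$, then $\dim U\leq\binom{\phi(U)}2$.
\item Let $V_0,V_1,\ldots\subset Q$ be subspaces with $V_{l+1}^+\subset V_l$ for all $l$. If $\dim V_0\leq d/2$, then $\dim V_l\leq\binom{a-l}2$ for all $l$.
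\end{enumerate}
\end{proposition}

\begin{proof}
a) Write $\phi=\phi(U)$. If $\pi(\Mf)\neq0$, then $\pi(\Mf)=Q$, and Lemma \ref{l:sheaf} gives
\[
\dim U\leq d/2\leq d-\dim U^+\leq\binom\psi2\leq\binom\phi2.
\]
If the support of $\Mt$ contains a curve through $z$, then $\phi\geq\tau\geq\sigma$. Hence $d\leq\phi(\phi+1)$, and $\dim U\leq d/2-\phi\leq\binom\phi2$.

In the remaining case $\pi(\Mt)=\pi(\Mf)=0$. Then $U$ injects into $H^0(\cE)$, and we conclude by \eqref{e:h0} and Lemma \ref{l:sheaf} a).

b) The case $l=0$ follows from \eqref{e:a}. Let $l\geq1$ and $b=a-l$, and suppose that $\dim V_{l-1}\leq\binom{b+1}2$. If $b\leq0$, then $V_l\subset V_{l-1}=0$. If $\phi(V_l)\geq b>0$, then $\dim V_l\leq\binom{b+1}2-b=\binom b2$. If $\phi(V_l)<b$, we apply a).
\end{proof}

The following consequence is a weak form of the bound in \cite{GP} on the postulation of a plane section.

\begin{lemma}\label{l:ideal}
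If $a\geq8$, then for every $j\geq0$
\[
\min\{d,\iota(j)\}\leq\frac12\binom{j+2}2+\frac12.
\]
\end{lemma}

\begin{proof}
Let $S_j\subset F$ be the orthogonal of the image of $R_j$ for the trace form. Then $S_{j+1}^+\subset S_j$ and
\begin{equation}\label{e:iota}
\iota(j)=\binom{j+2}2-d+\dim S_j.
\end{equation}
For $j\leq a-2$ we have $\iota(j)=0$ by \eqref{e:a}, and there is nothing to prove. In particular $\dim S_{a-2}=d-\binom a2\leq d/2$. Write $j=a-2+i$ with $i\geq0$. Proposition \ref{p:rankone} b) gives $\dim S_j\leq\binom{a-i}2$.

If $i\geq a-2$, then $\dim S_j\leq1$. So $\iota(j)+d\leq\binom{j+2}2+1$ by \eqref{e:iota}, as required.

If $0\leq i\leq a-3$, then by \eqref{e:iota} it suffices to show that $\binom{a-i}2+\frac12\binom{a+i}2\leq d$. The left side is convex in $i$. Its values at the two ends are $\frac34a(a-1)$ and $a^2-\frac72a+6$. For $a\geq8$ both are at most $a^2-3a+3\leq d$.
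\end{proof}

\subsection{Rank two}

We need the Grauert--M\"ulich theorem in the following form \cite[Chapter II, Theorem 2.1.4]{OSS}. Suppose that a vector bundle on $\PP^2_{\mathbb{C}}$ has generic splitting type $a_1\geq a_2\geq\cdots$ with $a_1-a_2\geq2$. Then it has a saturated subsheaf of rank one whose restriction to a general line is the summand $\OO(a_1)$.

This subsheaf is unique. So the statement holds over $\KK$, which embeds in $\mathbb{C}$. It extends to torsion-free sheaves by passing to the double dual.

\begin{proposition}\label{p:ranktwo}
Assume that $a\geq8$, and let $b$ be an integer with $2\leq b\leq a-1$. Let $U\subset F^2$ be a $\KK$-subspace such that
\begin{enumerate}[1.]
\item $U^+\subset W_2$;
\item $\dim(U^+\cap\Lambda)\leq d/2$ and $\dim(U\cap\Lambda)\leq\binom b2$ for every $F$-line $\Lambda$;
\item $\phi(U)\leq2b-1$.
\end{enumerate}
Then $\dim U\leq2\binom b2$.
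\end{proposition}

\begin{proof}
By Lemma \ref{l:orth}, $U^+$ is isotropic and $\dim U^+\leq d$. By Lemma \ref{l:sheaf} a),
\begin{equation}\label{e:budget}
\tau+\sum q_i+\psi\leq2b-1.
\end{equation}
The second assumption has the following consequence.
\begin{enumerate}
\item[$(*)$] If some subsheaf $\mathcal{N}\subset\cM$ has $\pi(\mathcal{N})$ contained in an $F$-line and $h^0(\cM/\mathcal{N})\leq\binom b2$, then $\dim U\leq2\binom b2$.
\end{enumerate}
We distinguish three cases.

\medskip
\emph{Case 1: $\pi(\Mf)\neq0$.} By Lemma \ref{l:sheaf} c), the $F$-subspace $\pi(\Mf)$ is isotropic, so it is an $F$-line $\Lambda$. By the same lemma, $\pi(\Mt)\subset\Lambda^\perp=\Lambda$. Lemma \ref{l:sheaf} b) gives
\[
\binom\psi2\geq d-\dim(U^+\cap\Lambda)\geq d/2,
\]
and therefore $\psi\geq a$. Now \eqref{e:budget} gives $\sum q_i\leq b$. By \eqref{e:h0}, we may apply $(*)$ with $\mathcal{N}=\Mt$.

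\medskip
\emph{Case 2: $\pi(\Mf)=0$ and $\pi(\Mt)\neq0$.} The support of $\Mt$ contains an integral curve $\Gamma$ through $z$. Its degree $e$ satisfies
\[
b\leq\sigma\leq e\leq\tau\leq2b-1.
\]
Hence $\sum q_i\leq b-1$ by \eqref{e:budget}. If $\pi(\Mt)$ is an $F$-line, we apply $(*)$ with $\mathcal{N}=\Mt$.

Suppose instead that $\pi(\Mt)=F^2$. Since $\tau<2\sigma$, the curve $\Gamma$ is the only curve through $z$ in the support of $\Mt$, and it has multiplicity one. Thus $(\Mt/\Mf)_z$ is a torsion-free $\OO_{\Gamma,z}$-module of rank one. It surjects onto $F^2$, so it is not cyclic. Consequently $\Gamma$ is singular at $z$.

Since $U^+\subset W_0$, Lemma \ref{l:sing} gives $\dim U^+\leq\iota(e)$. Also $\phi(U)\geq\tau\geq e$. By Lemma \ref{l:ideal},
\[
\dim U\leq\min\{d,\iota(e)\}-e\leq\frac{e(e-1)}4+1\leq b(b-1)-\frac{b-1}2+1.
\]
This is at most $b(b-1)$, because $2b-1\geq\sigma\geq7$.

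\medskip
\emph{Case 3: $\pi(\Mt)=0$.} Now $\pi$ factors through $\cE$, and $U$ injects into $H^0(\cE)$. If all $q_i\leq b$, then \eqref{e:h0} and \eqref{e:budget} give
\[
\dim U\leq\frac{b-1}2\sum q_i\leq b(b-1).
\]

Suppose that $q_1\geq b+1$. Then $\sum_{i\geq2}q_i\leq b-2$. By the Grauert--M\"ulich theorem there is a saturated subsheaf $\cL\subset\cE$ of rank one and degree $q_1-2$. (If $\cE$ has rank one, take $\cL=\cE$.) As in \eqref{e:h0},
\[
h^0(\cE/\cL)\leq\sum_{i\geq2}\binom{q_i}2\leq\binom b2.
\]
If $\pi(\cL)$ is contained in an $F$-line, we apply $(*)$ to the inverse image of $\cL$ in $\cM$.

Otherwise $\cL$ needs at least two generators at $z$. Write $\cL=\mathcal{I}(q_1-2)$, where $\mathcal{I}$ is an ideal of finite colength. Then $\mathcal{I}$ is contained in the ideal of $z$, so $h^0(\cL)\leq\iota(q_1-2)$. Since $\dim U\leq d$ and $q_1\leq2b-1$, Lemma \ref{l:ideal} gives
\[
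\dim(U\cap H^0(\cL))\leq\frac12\binom{q_1}2+\frac12\leq\frac{b-1}2\,q_1+\frac12.
\]
Adding the bound $h^0(\cE/\cL)\leq\frac{b-1}2\sum_{i\geq2}q_i$, we obtain
\[
\dim U\leq\frac{(b-1)(2b-1)}2+\frac12\leq b(b-1).\qedhere
\]
\end{proof}

\section{Proof of Theorem \ref{t:main1}}\label{s:main1}

We begin with irreducible subvarieties. Recall that $a\leq\sqrt d+2$, by \eqref{e:a}.

\begin{proposition}\label{p:explicit}
Let $Y\subset\PP^n$ be an integral subvariety of codimension two and degree $d>42$, and let $a$ be the least positive integer with $a(a-1)\geq d$. If $Y$ contains $N$ independent points, then
\[
N\leq\binom{a+n+2}{n}+\frac{(n-1)d}2.
\]
\end{proposition}

\begin{proof}
After a linear change of coordinates over $\mathbb{Q}$, we are in the setting of Section \ref{s:prelim}. If $d>\sigma(\sigma+1)$, then $\sigma<a$, and $Y$ lies on a hypersurface of degree $\sigma$ by Lemma \ref{l:laudal}. This forces $N<\binom{\sigma+n}n$, and we are done.

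So we assume that $d\leq\sigma(\sigma+1)$. As $a\geq8$, all the results of Section \ref{s:iso} apply. We will use the identity
\begin{equation}\label{e:vandermonde}
\sum_{l\geq0}\binom{l+m-1}{m-1}\binom{p-l}2=\binom{p+n-2}{n}\qquad(p\geq2).
\end{equation}

\medskip
\emph{Case 1: some $F$-line $\Lambda$ satisfies $\dim(W_4\cap\Lambda)>d/2$.} By Lemmas \ref{l:val} and \ref{l:orth},
\[
\langle W_0^+,W_4\rangle=\langle W_0,W_4^+\rangle\subset\langle W_0,W_3\rangle=0.
\]
The form induces a perfect pairing between $F^2/\Lambda$ and $\Lambda$. Therefore
\begin{equation}\label{e:small}
\text{the image of $W_0^+$ in $F^2/\Lambda$ has dimension less than $d/2$.}
\end{equation}

We claim that $\Lambda$ is defined over $k(Y)$. Choose a generator $w$ of $\Lambda$ with one coordinate equal to $1$. Since $\nabla_{ji}$ kills $T$, for $\kappa\in\KK$ and $v\in T$ we have
\[
\nabla_{ji}(\kappa v)=(\partial_{ji}\kappa-y_iD_j\kappa)v.
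\]
Thus $\nabla_{ji}W_0\subset W_0^+$. Suppose that $\nabla_{ji}w\neq0$ for some $j,i$. Then $\nabla_{ji}w\notin\Lambda$, and $\nabla_{ji}$ induces an $F$-linear isomorphism $\Lambda\to F^2/\Lambda$. It maps $W_4\cap\Lambda\subset W_0$ into the image of $W_0^+$, which contradicts \eqref{e:small}. Hence $w\in k(Y)^2$, as claimed.

Let $\rho:k(Y)^2\to k(Y)$ be a surjection with kernel $k(Y)w$, and put $\overline T=\rho(T)$. Then $W_0(\overline T)$ is the image of $W_0$ in $F^2/\Lambda\cong F$. So $\dim W_0(\overline T)<d/2$ by \eqref{e:small}. Lemma \ref{l:val} and Proposition \ref{p:rankone} b) give $\dim W_l(\overline T)\leq\binom{a-l}2$ for all $l$. By Lemma \ref{l:points}, \eqref{e:count} and \eqref{e:vandermonde},
\[
N\leq\dim_k\overline T\leq\binom{a+n-2}n.
\]

\medskip
\emph{Case 2: every $F$-line $\Lambda$ satisfies $\dim(W_4\cap\Lambda)\leq d/2$.} Proposition \ref{p:rankone} b) applies to the spaces $W_{4+l}\cap\Lambda$, and gives
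\begin{equation}\label{e:lines}
\dim(W_{4+l}\cap\Lambda)\leq\binom{a-l}2\qquad\text{for all }l\geq0\text{ and all }\Lambda.
\end{equation}
We show by induction on $l$ that
\begin{equation}\label{e:decay}
\dim W_{4+l}\leq2\binom{a-l}2.
\end{equation}
For $l=0$ this follows from $\dim W_4\leq\dim W_2\leq d$. Let $l\geq1$, and put $b=a-l$ and $U=W_{4+l}$. If $b\leq1$, then $U=0$ by \eqref{e:lines}. Let $b\geq2$. We have $U^+\subset W_{3+l}\subset W_4$, and $\dim U^+\leq b(b+1)$ by induction. If $\phi(U)\geq2b$, then $\dim U\leq b(b-1)$. If $\phi(U)\leq2b-1$, then Proposition \ref{p:ranktwo} gives the same bound. This proves \eqref{e:decay}.

We also have $\dim W_l\leq d$ for $l=2,3$, and $\dim W_l\leq2d$ for $l=0,1$. Hence $\dim W_l\leq2\binom{a+4-l}2$ for $l\geq2$, and the same bound holds for $l=0,1$ after adding $d$. By Lemma \ref{l:points}, \eqref{e:count} and \eqref{e:vandermonde},
\[
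2N\leq\dim_kT\leq2\binom{a+n+2}n+(1+m)d.\qedhere
\]
\end{proof}

The lower bound is the standard construction by complete intersections (cf. \cite{Le}). We state it on any manifold for later use.

\begin{lemma}\label{l:ci}
Let $A$ be a very ample divisor on a projective manifold $X$ of dimension $n\geq3$. Then $\mc(s^2A^2)\geq h^0((s-1)A)$ for every $s\geq1$.
\end{lemma}

\begin{proof}
Let $\Sigma$ be a set of $h^0((s-1)A)$ general points. For each $p\in\Sigma$, some section of $(s-1)A$ vanishes on $\Sigma\setminus\{p\}$ but not at $p$.

Let $x\notin\Sigma$. Multiplying by a section of $A$ that vanishes at $x$ but not at $p$, we get a section of $sA$ that is nonzero at $p$ and zero at the other points of $\Sigma\cup\{x\}$. With these sections we can correct any section of $sA$ that is nonzero at $x$ so that it vanishes on $\Sigma$.

Thus the members of $|sA|$ through $\Sigma$ have no other base point. Two general such members meet properly, in a cycle of class $s^2A^2$ containing $\Sigma$.
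\end{proof}

\begin{proof}[Proof of Theorem \ref{t:main1}]
Adding a linear subspace to a cycle shows that $N_n(d)$ is nondecreasing in $d$. Lemma \ref{l:ci} with $s=\lfloor\sqrt d\rfloor$ gives
\[
N_n(d)\geq\binom{s-1+n}n\geq\frac{s^n}{n!},
\]
which is the required lower bound.

A subvariety of codimension two and degree at most $42$ lies on a hypersurface of degree $42$. So it contains fewer than $\binom{42+n}n$ independent points. Together with Proposition \ref{p:explicit}, this gives a constant $C_n$ such that an integral subvariety of codimension two and degree $d$ contains at most
\[
f(d):=\frac{d^{n/2}}{n!}+C_n\,d^{(n-1)/2}
\]
independent points.

Chow varieties are projective. Hence the $N$-tuples lying on some effective cycle of given dimension and degree form a closed set. It follows that any $N_n(d)$ points lie on an effective cycle of codimension two and degree $d$. Take the points to be independent, and let $d_1,d_2,\dots$ be the degrees of the irreducible components of the cycle. Both exponents in $f$ are at least one, so
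\[
N_n(d)\leq\sum f(d_i)\leq f(d).\qedhere
\]
\end{proof}

\section{Proof of Theorem \ref{t:main2} and Corollary \ref{c:three}}\label{s:main2}

The passage from $\PP^n$ to an arbitrary manifold uses the classical degeneration of a projective variety to a cone over a linear section. We put $N_n(0)=0$.

\begin{lemma}\label{l:degen}
Let $A$ be a very ample divisor on $X$, and let $\alpha$ be an effective integral class of codimension two. Put $e=A^n$ and $d=A^{n-2}\cdot\alpha$. Then
\[
\mc(\alpha)<e\big(N_n(\lfloor d/e\rfloor)+1\big).
\]
\end{lemma}

\begin{proof}
Put $N=N_n(\lfloor d/e\rfloor)+1$, and suppose that $\mc(\alpha)\geq eN$. By the closedness used above, any $eN$ points of $X$ lie on an effective cycle in $X$ of dimension $n-2$ and degree $d$.

Embed $X$ in $\PP^r$ by $|A|$. Choose homogeneous coordinates $(x;w)=(x_1,\dots,x_n;w_0,\dots,w_{r-n})$ such that $\{x=0\}$ meets $X$ transversally in $e$ points $(0;w^{(i)})$. Near the $i$-th point, $X$ has a holomorphic parametrization $x\mapsto(x;w^{(i)}(x))$ with $w^{(i)}(0)=w^{(i)}$. Let $P_i\cong\PP^n$ be the closure of
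\[
P_i^\circ:=\{(x;w^{(i)}):x\in\mathbb{C}^n\}.
\]
Note that $P_i^\circ$ does not meet $P_j$ for $j\neq i$.

For $\eta\neq0$, consider the automorphism $g_\eta(x;w)=(x/\eta;w)$ of $\PP^r$. For each fixed $x\in\mathbb{C}^n$,
\begin{equation}\label{e:limit}
g_\eta\big(\eta x;w^{(i)}(\eta x)\big)\longrightarrow(x;w^{(i)})\qquad\text{as }\eta\to0.
\end{equation}
So any limit of the cycles $g_\eta(X)$ contains all the $P_i$. It has degree $e$, hence it equals $\sum P_i$.

Choose $N$ general points in each $P_i^\circ$. By \eqref{e:limit}, these $eN$ points are limits of points of $g_\eta(X)$. Take a cycle of degree $d$ in $g_\eta(X)$ through the approximating points, and pass to a limit in the Chow variety. We obtain an effective cycle of dimension $n-2$ and degree $d$, supported on $\bigcup P_i$, that contains all the chosen points.

A component of this cycle that meets $P_i^\circ$ is contained in $P_i$ and meets no other $P_j^\circ$. So for some $i$, the components meeting $P_i^\circ$ have total degree at most $\lfloor d/e\rfloor$. They contain $N$ general points of $P_i$, contrary to the choice of $N$.
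\end{proof}

\begin{proof}[Proof of Theorem \ref{t:main2}]
The right side of \eqref{e:main2} is unchanged when $A$ is replaced by a multiple, so we may assume that $A$ is very ample. By continuity and homogeneity of the mobility, we may assume that $\alpha$ is integral and effective. Apply Lemma \ref{l:degen} to $l\alpha$. By Theorem \ref{t:main1},
\[
\mc(l\alpha)\leq\frac{e}{n!}\Big(\frac{ld}{e}\Big)^{n/2}+O\big(l^{(n-1)/2}\big).
\]
This gives $\mob(\alpha)\leq d^{n/2}/e^{(n-2)/2}$, which is \eqref{e:main2}.

Taking $A=H$ and $\alpha=H^2$, we get $\mob(H^2)\leq H^n$. Conversely, choose $p$ such that $pH$ is very ample. Lemma \ref{l:ci} gives
\[
\mc(s^2p^2H^2)\geq h^0((s-1)pH)=\frac{(sp)^nH^n}{n!}+O(s^{n-1}).
\]
Hence $\mob(H^2)\geq H^n$.
\end{proof}

\begin{proof}[Proof of Corollary \ref{c:three}]
For $n=3$, inequality \eqref{e:main2} reads
\[
\mob(\alpha)\leq\Big(\frac{A\cdot\alpha}{(A^3)^{1/3}}\Big)^{3/2}.
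\]
By scaling and continuity, it holds for every nef and big real class $A$. Thus $\mob(\alpha)\leq\hvol(\alpha)$. The opposite inequality is the first half of \eqref{e:lx}.
\end{proof}

\end{document}
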